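# Vacuum Blocks on Schottky Curves and their Quotients at Large Central Charge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Virasoro vacuum block of every classical Schottky group has a complete asymptotic expansion in $1/c$, as the central charge $c$ tends to infinity through the integers. The leading term is the product over closed geodesics predicted by Yin and by Giombi, Maloney and Yin. The theorem also covers cyclic quotients, whose branch points carry weights proportional to $c$. The sewing parameters need not be small.

**Contents**

1. Introduction
2. Equivariant Vacuum States
3. The Invariant Part of the Fock Space
4. Asymptotic Analysis of the Sewing Series
5. The Hyperelliptic Case

Appendix A. Rational Functions Bounded on a Progression

References

## 1. Introduction

Fix a Kleinian group $\Gamma$ built from disjoint round discs in the Riemann sphere. It has $g$ loxodromic generators, which pair off $2g$ discs, and an elliptic generator of order $n_j$ for each of $s$ further discs (Definition 2.5). Let $\Omega$ be its domain of discontinuity and put $Y=\Omega/\Gamma$. For $s=0$ these are exactly the classical Schottky groups. In general $Y=X/\langle\tau\rangle$, where $X$ is uniformised by a Schottky group and $\tau$ is an automorphism of order $n=\operatorname{lcm}(n_j)$. We put $n=1$ if $s=0$.

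Let $F_c$ be the Virasoro conformal block on $Y$ obtained by summing over the vacuum module along each circle. A branch point of order $n_j$ carries a primary field of weight $\frac c{24}(1-n_j^{-2})$. The block is written in the projective structure inherited from $\Omega$.

Our main result, Theorem 4.4, determines $F_c$ for large $c$. As $c\to\infty$ through the multiples of $n$,

$$F_c\sim Z(\Gamma)+\frac{F^{(1)}}c+\frac{F^{(2)}}{c^2}+\cdots,\qquad Z(\Gamma)=\prod_{[\gamma]}\prod_{k\ge2}(1-q_\gamma^k)^{-1/2}.$$

Here $[\gamma]$ runs over the primitive conjugacy classes of infinite order, and $q_\gamma$ is the multiplier of $\gamma$. As a consequence, Zamolodchikov's monodromy prescription is valid for these blocks (Corollary 4.5).

The argument runs as follows. Each term of the series $F_c$ has a limit which is easy to find. The problem is to bound the terms uniformly in $c$, since those of level comparable to $c$ could a priori be exponentially large. We first replace the primary fields on $Y$ by equivariant vacuum states on a cover (Lemma 2.4). The Cauchy–Schwarz inequality then reduces the problem to a bound for the norms of states attached to spheres with round holes.

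These states are restrictions of Gaussian states of $c$ free bosons, whose norms do grow exponentially. However, the Virasoro vacuum module consists of $O(c)$-invariant vectors, so we may average over one copy of $O(c)$ at each hole. The squared norm of the average is a Haar integral of a determinant. Because the holes are round, only non-trivial words in the orthogonal matrices occur in the logarithm of this determinant. Its mean is therefore bounded, and concentration of measure bounds the integral (Proposition 3.1).

Finally, each term of $F_c$ is a rational function of $c$. Markov's inequality turns the bound at the integers into bounds for all its Taylor coefficients in $1/c$. Hyperelliptic curves are worked out as an example.

Our starting point is the paper of Andersen and Grove [3]. They pass from equivariant bundles on $X$ to parabolic bundles on $Y$ in order to study Chern–Simons theory and its large level limit, see also [1]. We study that limit for the group $SL_2(\mathbb R)$. There Virasoro blocks take the place of non-abelian theta functions [26], and the critical points are hyperbolic structures. The block $F_c$ is the state of the handlebody $\mathbb H^3/\Gamma$. For $s=0$, passing to the hyperbolic metric on $Y$ introduces the Liouville action, which is the renormalised volume by [21] and [25]. The theorem says that this factor accounts for all the exponential behaviour.

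That $F_c$ is the perturbative partition function of gravity on the handlebody was conjectured by Yin [27]. Giombi, Maloney and Yin [17] computed the one-loop term $|Z(\Gamma)|^2$. The product itself goes back to McIntyre and Takhtajan [23]. The formula has been tested and used as an identity of formal series in the sewing parameters [20], [10].

Exponentiation of blocks with weights proportional to $c$ was proposed by Zamolodchikov [28]. It is derived order by order in [7] and [16], and Appendix C of [16] explains why the argument there does not cover vacuum blocks. An analytic result for the one-point torus block is in [13], and blocks for fixed $c>25$ are constructed on Teichmüller space in [5]. We know of no earlier proof of the expansion on the whole classical Schottky space in a genus $g\ge2$.

Several of our tools are borrowed. Free bosons are used to count powers of $c$ in [20]. Haar integrals for singlet sectors are standard in physics, see for example [24]. The use of Markov's inequality in the variable $1/c$ is the polynomial method of Chen, Garza-Vargas, Tropp and van Handel [9].

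Two restrictions remain. The proof does not reach non-classical Schottky groups, and it requires $c$ to be an integer. We make no claim about closed three-manifolds.

## 2. Equivariant Vacuum States

Let $V_c$ be the vacuum module of the Virasoro algebra

$$[L_k,L_l]=(k-l)L_{k+l}+\tfrac c{12}(k^3-k)\delta_{k+l,0}.$$

It has the basis $L_{-k_1}\cdots L_{-k_p}\mathbf 1$ with $k_1\ge\dots\ge k_p\ge2$. The *level* of this monomial is $\sum k_i$. The subspace of level $N$ has dimension at most $e^{3\sqrt N}$.

Let $(\ ,\ )$ be the bilinear form with $(\mathbf 1,\mathbf 1)=1$ for which $L_k$ is adjoint to $L_{-k}$. Its Gram matrix $G_N(c)$ at level $N$ has polynomial entries of degree at most $N$. By the vacuum determinant formula [18], the zeros of $\det G_N$ are of the form $1-6(p-q)^2/pq$, with $p,q\ge2$ coprime and $(p-1)(q-1)\le N$. Hence

$$\text{all zeros of }\det G_N\text{ lie in }[-3N,1).\tag{2.1}$$

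For a positive integer $c$, the form is positive definite on the real span of the monomials. This defines a Hermitian norm on $V_c$ and its tensor powers.

Write $\mathbb D$ for the closed unit disc and $\iota(z)=1/z$. A *configuration* is a tuple $\phi=(\phi_1,\dots,\phi_m)$ of Möbius maps such that the discs $D_a=\phi_a(\mathbb D)$ are disjoint. It has *margin* $r>1$ if the discs $\phi_a(r\mathbb D)$ are disjoint. Every configuration has a margin.

Put $T(z)=\sum L_kz^{-k-2}$, and denote its rational vacuum correlation functions by $\langle T(x_1)\cdots T(x_p)\rangle$. The genus zero conformal block of $\phi$ (see [15]) is the linear form $\omega_\phi$ on $V_c^{\otimes m}$ given by

$$\omega_\phi\Big(\bigotimes_a T(z_{a1})\cdots T(z_{ap_a})\mathbf 1\Big)=\Big\langle\prod_{a,i}\phi_a'(z_{ai})^2\,T(\phi_a(z_{ai}))\Big\rangle.\tag{2.2}$$

The right side is expanded in the region $1>|z_{a1}|>|z_{a2}|>\cdots$. The form is unchanged if all the $\phi_a$ are composed on the left with one Möbius map.

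**Definition 2.3.** Let $\gamma$ be a Möbius map of finite order $\nu\ge2$, and suppose that $(\chi,\gamma\chi,\dots,\gamma^{\nu-1}\chi)$ is a configuration. Let $\Delta:V_c\to V_{c/\nu}^{\otimes\nu}$ be the map of Virasoro modules sending $\mathbf 1$ to $\mathbf 1^{\otimes\nu}$. The *equivariant vacuum state* is the linear form

$$\omega_{\gamma,\chi}=\omega_{(\chi,\gamma\chi,\dots,\gamma^{\nu-1}\chi)}\circ\Delta$$

on $V_c$.

The next lemma identifies this state on the quotient sphere. It is the usual description of twist fields [8]. Let $|h\rangle$ be a normalised highest weight vector of weight $h$, and let $S$ be the Schwarzian derivative.

**Lemma 2.4.** *Choose the coordinate so that $\gamma(x)=\zeta x$. Put $\psi(z)=\chi(z)^\nu$ and $h=\frac c{24}(1-\nu^{-2})$. Then*

$$\omega_{\gamma,\chi}\big(T(z_1)\cdots T(z_p)\mathbf 1\big)=\langle h|\prod_i\Big(\psi'(z_i)^2T(\psi(z_i))+\tfrac c{12}S\psi(z_i)\Big)|h\rangle .$$

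*Proof.* On $V_{c/\nu}$, the operators $\hat L_k=\nu^{-1}L_{\nu k}+h\delta_{k,0}$ satisfy the Virasoro relations with central charge $c$. The vacuum is a highest weight vector of weight $h$ for them. If $\hat T$ is their generating series, then

$$\sum_{i=0}^{\nu-1}\zeta^{2i}T(\zeta^ix)=\nu\sum_kL_{\nu k}x^{-\nu k-2}=\nu^2x^{2\nu-2}\hat T(x^\nu)-\frac{\nu^2h}{x^2}.$$

The last term is $\frac c{12}S(x^\nu)$. Substitute $x=\chi(z)$ and use (2.2). $\square$

**Definition 2.5.** A *classical datum* consists of the following.

1. A configuration $\phi$ of $m=2g+s\ge2$ discs, indexed by $\pm1,\dots,\pm g$ and $g+1,\dots,g+s$.
2. For each $j>g$, a Möbius map $\gamma_j$ of order $n_j\ge2$ such that $(\gamma_j^i\phi_j\iota)_{0\le i<n_j}$ is a configuration.

The datum has margin $r$ if all these configurations do. For $1\le|a|\le g$ put $\gamma_a=\phi_a\iota\phi_{-a}^{-1}$. Let $\Gamma$ be the group generated by the $\gamma_a$ and the $\gamma_j$.

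The data with given $g$, $s$ and $n_j$ form a complex manifold. By Klein's combination theorem [22], $\Gamma$ is the free product of the cyclic groups generated by $\gamma_1,\dots,\gamma_{g+s}$. The curve $Y=\Omega/\Gamma$ is obtained from the common exterior of the discs by gluing $\partial D_{-a}$ to $\partial D_a$, and by attaching the sphere $\mathbb P^1/\langle\gamma_j\rangle$, minus a disc, along $\partial D_j$. It has genus $g$ and $2s$ branch points.

Send the loxodromic generators to $0\in\mathbb Z/n$ and $\gamma_j$ to $n/n_j$. The kernel of this surjection is torsion free, and it uniformises the curve $X$ of the introduction.

Let $\mathbf e_N\in V_c\otimes V_c$ be the tensor inverse to the form at level $N$. Let $\mathbf b_{j,N}$ be the vector of level $N$ which represents $\omega_{\gamma_j,\phi_j\iota}$ at that level.

**Definition 2.6.** The *vacuum block* of the datum is the series $F_c=\sum_{N\ge0}a_N(c)$, where

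$$a_N(c)=\sum\omega_\phi\big(\mathbf e_{N_1}\otimes\dots\otimes\mathbf e_{N_g}\otimes\mathbf b_{g+1,N_{g+1}}\otimes\dots\otimes\mathbf b_{g+s,N_{g+s}}\big).$$

Here $\mathbf e_{N_a}$ occupies the factors $\pm a$. The sum is over the indices with $2\sum_{a\le g}N_a+\sum_{j>g}N_j=N$.

For $s=0$ this is the sewing series of [27] and [20]. By Lemma 2.4, for general $s$ it is the sewing series on $Y$ with primary fields of weight $\frac c{24}(1-n_j^{-2})$ at the branch points.

*Remark 2.7.* Replace each $\phi_a$ by $\phi_a^t(z)=\phi_a(tz)$, and conjugate $\gamma_j$ so that $\phi_j^{-1}\gamma_j\phi_j$ does not change. For $0<|t|\le r$ this is again a classical datum. The vectors $\mathbf b_{j,N}$ stay the same, and $a_N(c)$ is multiplied by $t^N$.

**Lemma 2.8.** *For $N\ge1$ we have $a_N=P/Q$ with polynomials $P$ and $Q$ in $c$, where $\deg Q\le e^{C\sqrt N}$ and the zeros of $Q$ lie in $|c|\le3N$. The polynomial $Q$ depends only on $N$ and $g+s$, and $C$ depends only on $g+s$. The coefficients of $P$ are holomorphic in the datum.*

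*Proof.* By (2.2), the values of $\omega_\phi$ and $\omega_{\gamma,\chi}$ on monomials are polynomials in $c$ with holomorphic coefficients. Take $Q=\prod_{M\le N}(\det G_M)^{g+s}$ and use (2.1). $\square$

## 3. The Invariant Part of the Fock Space

The central estimate is the following.

**Proposition 3.1.** *Fix $m$, $\nu$ and $r>1$. There is a constant $C$ with these properties.*

1. *For every configuration $\phi$ of $m$ discs with margin $r$, and every positive integer $c$, we have $\|\omega_\phi\|\le C$.*
2. *If the configuration in Definition 2.3 has margin $r$, and $c$ is a positive multiple of $\nu$, then $\|\omega_{\gamma,\chi}\|\le C$.*

The proof needs three lemmas. In this section, $C$ denotes constants depending only on $m$, $\nu$ and $r$.

For $p=1,2$ and $k\ge p$, put $e^p_k(z)=\binom{k+p-1}{2p-1}^{1/2}z^{k-p}$. Thus $\sum_ke^p_k(z)e^p_k(w)=(1-zw)^{-2p}$. For a configuration $(\varphi,\psi)$ of two discs, define a matrix $M_p(\varphi,\psi)$ by

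$$\left(\frac{\varphi'(z)\psi'(w)}{(\varphi(z)-\psi(w))^2}\right)^p=\sum_{k,l\ge p}M_p(\varphi,\psi)_{kl}\,e^p_k(z)e^p_l(w).\tag{3.2}$$

Let $A_p(\phi)$ be the symmetric block matrix with blocks $M_p(\phi_a,\phi_b)$ for $a\ne b$, and with zero diagonal blocks. The next lemma is a form of Grunsky's inequality.

**Lemma 3.3.** *If $\phi$ has margin $r$, then $\|A_1(\phi)\|\le r^{-2}$. Each block has trace norm at most $\sum_{k\ge1}r^{-2k}$.*

*Proof.* We may assume that no disc contains $\infty$. The functions

$$\epsilon_{a,k}=\pi^{-1/2}(e^1_k\circ\phi_a^{-1})\,(\phi_a^{-1})'\,1_{D_a}$$

are orthonormal in $L^2(\mathbb C)$. The Beurling transform $\mathcal B$, with kernel $-\pi^{-1}(x-y)^{-2}$, is unitary on this space. By (3.2),

$$\langle\mathcal B\bar\epsilon_{b,l},\epsilon_{a,k}\rangle=-M_1(\phi_a,\phi_b)_{kl}\qquad(a\ne b).$$

For $a=b$ the left side is zero. Indeed $\mathcal B(\bar z^k1_{\mathbb D})=-z^{-k-2}1_{\mathbb C\setminus\mathbb D}$, so the transform of an antiholomorphic function on a round disc vanishes on that disc. Hence $\|A_1(\phi)\|\le1$ for every configuration.

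Now $A_1(\phi)=RA_1(\phi^r)R$, where $R$ multiplies the $k$-th basis vector of each block by $r^{-k}$. Both claims follow. $\square$

Let $\mathcal F_c$ be the Fock space of $c$ free bosons $J^i(z)=\sum J^i_kz^{-k-1}$, with contraction $\delta^{ij}(z-w)^{-2}$. The field $T=\frac12\sum_i{:}J^iJ^i{:}$ gives a unitary Virasoro representation of central charge $c$. It commutes with the unitary action of $O(c)$. So $V_c$ embeds isometrically in the $O(c)$-invariant part of $\mathcal F_c$.

The space $\mathcal F_c^{\otimes m}$ is the symmetric Fock space of $\ell^2\otimes\mathbb C^m\otimes\mathbb C^c$. Its creation operators $b^*_\mu$ are the $J^i_{-k}/\sqrt k$ in the various factors. For a symmetric matrix $A$, define the *Gaussian form* $\Psi_A$ by

$$\Psi_A(b^*_{\mu_1}\cdots b^*_{\mu_p}\mathbf 1)=\sum_{\text{pairings}}\ \prod_{\text{pairs }\{i,j\}}A_{\mu_i\mu_j}.$$

If $A$ and $A'$ are Hilbert–Schmidt and have operator norm less than one, then $\Psi_A$ and $\Psi_{A'}$ are bounded. Their inner product has modulus $|\det(1-A^*A')|^{-1/2}$, see [6].

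We treat the two parts of Proposition 3.1 together, with the following notation.

*Case 1.* Put $\omega=\omega_\phi$, $K=O(c)^m$ and $A=A_1(\phi)\otimes1$.

*Case 2.* Put $\omega=\omega_{\gamma,\chi}$ and $K=O(c)$. Write $\mathbb C^c=\mathbb C^\nu\otimes\mathbb C^{c/\nu}$, let $\sigma$ be the cyclic shift of the first factor, and put

$$A=A_1(\chi,\gamma\chi,\dots,\gamma^{\nu-1}\chi)\otimes1=\sum_{i=1}^{\nu-1}M_1(\chi,\gamma^i\chi)\otimes\sigma^i.$$

In both cases set, for $u\in K$,

$$W(u)=A^*uAu^{-1},\qquad f(u)=-\tfrac12\log|\det(1-W(u))|=\tfrac12\operatorname{Re}\sum_{k\ge1}\frac{\operatorname{Tr}W(u)^k}k.$$

By Lemma 3.3, $\|W(u)\|\le\theta:=r^{-4}$, and the trace norm satisfies $\|W(u)\|_1\le Cc$.

**Lemma 3.4.** *We have $\|\omega\|^2\le\int_Ke^{f(u)}\,du$.*

*Proof.* The form $\omega_\phi$ extends to $\mathcal F_c^{\otimes m}$ by the analogue of (2.2) in which $J^i(z)$ is replaced by $\phi_a'(z)J^i(\phi_a(z))$. We evaluate the extension by Wick's rule.

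Since $\phi_a$ is a Möbius map, a contraction within one disc equals $(z-w)^{-2}$. This contains only negative powers of the larger variable. Creation operators are the coefficients of non-negative powers, so these contractions contribute nothing. The other contractions are given by (3.2). Thus in Case 1, $\omega$ is a restriction of $\Psi_A$. The same holds in Case 2, because the identification $\mathcal F_c=\mathcal F_{c/\nu}^{\otimes\nu}$ induces $\Delta$.

On $K$-invariant vectors, $\Psi_A$ agrees with its average $\bar\Psi=\int_K\Psi_{uAu^{-1}}\,du$. Averaging is an orthogonal projection, so

$$\|\omega\|^2\le\|\bar\Psi\|^2=\int_K\langle\Psi_{uAu^{-1}},\Psi_A\rangle\,du\le\int_Ke^{f}du.\qquad\square$$

**Lemma 3.5.** *We have $\big|\int_Kf\,du\big|\le C$.*

*Proof.* Put $y_k(c)=c^{-1}\int_K\operatorname{Tr}W(u)^k\,du$. Then $|y_k(c)|\le C\theta^{k-1}$.

Expand $A$ in its blocks. This writes $y_k(c)$ as a finite linear combination, with coefficients independent of $c$, of integrals $c^{-1}\int_K\operatorname{tr}w\,du$. In Case 1,

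$$w=u_{a_1}u_{b_1}^{-1}\cdots u_{a_k}u_{b_k}^{-1},\qquad a_i\ne b_i\ne a_{i+1},$$

because $A$ has no diagonal blocks. In Case 2,

$$w=\sigma^{-i_1}u\sigma^{j_1}u^{-1}\cdots\sigma^{-i_k}u\sigma^{j_k}u^{-1},$$

and each of these powers of $\sigma$ has trace zero.

Independent Haar orthogonal matrices are asymptotically free Haar unitaries. They are also asymptotically free from bounded deterministic matrices with a limit distribution [12]. In both cases, therefore, $y_k(c)\to0$ as $c\to\infty$.

Next we use the Weingarten formula [12], [11]. The integral over $O(c)$ of a product of an odd number of entries is zero. For $2l$ entries and $c\ge l$, it is a sum over two pairings, one of the row indices and one of the column indices. Each term is a product of Kronecker symbols times a weight. The weights are linear combinations, with constant coefficients, of the functions

$$\prod_{(i,j)\in\lambda}(c+2j-i-1)^{-1},\qquad\lambda\text{ a partition of }l.$$

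In our integrals $l\le k$ for each factor of $K$. Summing over the indices gives products of traces of the identity or of powers of $\sigma$. Each of these is identically $c$ or identically $0$.

Hence, for $c>2k$, the function $y_k$ is rational. Its denominator divides $\prod_{|j|\le2k}(c-j)^{m'k}$, where $m'$ is the number of factors of $K$. Apply Lemma A.1 with $D=5m'k^2$ and $J=1$. Since $y_k(\infty)=0$, we obtain

$$\Big|\int_K\operatorname{Tr}W^k\,du\Big|=c\,|y_k(c)|\le Ck^8\theta^{k-1}.$$

Now divide by $k$ and sum. $\square$

*Proof of Proposition 3.1.* Since $|f|\le Cc$, we may assume that $c\ge3$. The operator $A$ is a sum of boundedly many terms. Each is the tensor product of an operator on $\ell^2$ of bounded trace norm with a matrix of norm one. Therefore

$$|f(u)-f(u')|\le\frac{\|W(u)-W(u')\|_1}{2(1-\theta)}\le C\sum_a\|u_a-u_a'\|_1,\tag{3.6}$$

where $u_a$ are the components of $u$.

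Multiplying $u_a$ by a reflection changes it by $2$ in trace norm. So the means of $f$ over the connected components of $K$ differ by at most $C$. By Lemma 3.5, each of these means is at most $C$.

For $c\times c$ matrices we have $\|\cdot\|_1\le\sqrt c\,\|\cdot\|_2$. So (3.6) also shows that $f$ is $L$-Lipschitz for the Hilbert–Schmidt metric, with $L=C\sqrt c$. Each component $K'$ of $K$ is isometric to a power of $SO(c)$, which has Ricci curvature $(c-2)/4$. The Bakry–Émery criterion and Herbst's argument [4, §2.3 and §4.4] give, for the normalised measure on $K'$,

$$\int_{K'}e^f\le\exp\Big(\int_{K'}f+\frac{2L^2}{c-2}\Big).$$

The right side is bounded independently of $c$. Lemma 3.4 completes the proof. $\square$

**Corollary 3.7.** *Fix $g$, $s$, the $n_j$ and $r>1$. There are $C$ and $\vartheta<1$ such that $|a_N(c)|\le C\vartheta^N$ for all $N$, all data of margin $r$, and all positive multiples $c$ of $n$.*

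*Proof.* Put $t=\sqrt r$. The configuration $\phi^t$ has margin $t$, so $\|\omega_{\phi^t}\|\le C$. We also have $\|\mathbf b_{j,M}\|\le C$. In a real orthonormal basis one sees that $\|\mathbf e_M\|^2$ is the dimension of the level $M$ subspace. By Remark 2.7,

$$t^N|a_N(c)|\le C(N+1)^{m}e^{3g\sqrt N}.\qquad\square$$

## 4. Asymptotic Analysis of the Sewing Series

We begin with the product $Z(\Gamma)$. The *letters* of $\Gamma$ are the elements $\gamma_a$ with $1\le|a|\le g$, and the elements $\gamma_j^i$ with $j>g$ and $0<i<n_j$. The letter $\gamma_a$ has *source* $-a$ and *target* $a$. The letter $\gamma_j^i$ has source and target $j$. Each letter maps the exterior of its source disc into its target disc.

A word $\lambda_k\cdots\lambda_1$ is *cyclically reduced* if the target of $\lambda_i$ differs from the source of $\lambda_{i+1}$ for every $i$ modulo $k$. By the normal form in a free product, these words, up to rotation, correspond bijectively to the conjugacy classes of infinite order. Such an element $\gamma$ is loxodromic. We write $q_\gamma$ for its derivative at the attracting fixed point. It is *primitive* if it is not a proper power.

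Grouping the words as powers of primitive ones gives

$$Z(\Gamma):=\exp\Big(\frac12\sum_{k\ge1}\frac1k\sum_{\substack{\gamma\text{ cyclically reduced}\\\text{of length }k}}\frac{q_\gamma^2}{1-q_\gamma}\Big)=\prod_{[\gamma]\text{ primitive}}\ \prod_{l\ge2}(1-q_\gamma^l)^{-1/2}.\tag{4.1}$$

The classes of $\gamma$ and $\gamma^{-1}$ are counted separately when they differ. We recall the classical proof of convergence.

**Lemma 4.2.** *The series in (4.1) converges absolutely. The function $Z(\Gamma)$ is holomorphic in the datum and has no zeros.*

*Proof.* Place $\infty$ outside the discs, and choose a small closed disc $U\subset\mathbb C$ in their common exterior. The sets $\gamma(U)$ with $\gamma\ne1$ are disjoint and lie in $\bigcup D_a$.

Let $\gamma=\lambda_k\cdots\lambda_1$ be cyclically reduced. Its pole lies in the source disc of $\lambda_1$. Its attracting fixed point lies in the target disc of $\lambda_k$, which is a different disc. Now $|\gamma'(x)|$ is a constant divided by the squared distance from $x$ to the pole. Hence $|q_\gamma|^2\le C\operatorname{area}\gamma(U)$, and $\sum|q_\gamma|^2$ is locally bounded in the datum.

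If the margin is $r$, Schwarz's lemma gives $|q_\gamma|\le1/r$. The claims follow from Vitali's theorem. $\square$

**Proposition 4.3.** *The limits $a_N(\infty)=\lim_{c\to\infty}a_N(c)$ exist, and $\sum_Na_N(\infty)=Z(\Gamma)$.*

*Proof.* Wick's rule for the free bosons gives

$$\langle T(x_1)\cdots T(x_p)\rangle=\sum_\pi\Big(\frac c2\Big)^{\#\text{cycles of }\pi}\prod_i(x_i-x_{\pi(i)})^{-2},$$

where $\pi$ runs over the permutations without fixed points. After division by $(c/2)^{p/2}$, only the pairings survive as $c\to\infty$.

Use the basis of ordered monomials in the operators

$$\ell_k=\Big(\frac c2\binom{k+1}3\Big)^{-1/2}L_{-k},\qquad k\ge2,$$

and identify it with the basis of monomials in creation operators $b_k^*$ of a Fock space. As in Lemma 3.4, contractions within one disc do not contribute. So the values of $\omega_\phi$ on monomials tend to those of $\Psi_{A_2(\phi)}$.

Apply this to the configuration $(tz,\iota)$ with $0<|t|<1$. It computes the form $(\ ,\ )$ up to a factor $t^N$ at level $N$. We find that each Gram matrix tends to the corresponding Gram matrix of the Fock space, which is invertible. Also $\Delta$ turns $\ell_k$ into $\nu^{-1/2}$ times the sum of the operators $\ell_k$ of the $\nu$ factors. Hence $\omega_{\gamma,\chi}$ tends to the Gaussian form of $\sum_{i=1}^{\nu-1}M_2(\chi,\gamma^i\chi)$.

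Level by level, the vector inserted in Definition 2.6 thus tends to $\exp(\frac12\sum B_{\mu\mu'}b^*_\mu b^*_{\mu'})\mathbf 1$. The non-zero blocks of $B$ are

$$B_{-a,a}=1\quad(1\le|a|\le g),\qquad B_{jj}=\sum_{i=1}^{n_j-1}M_2(\phi_j\iota,\gamma_j^i\phi_j\iota)\quad(j>g).$$

Wick's rule now gives an identity of formal power series,

$$\sum_Na_N(\infty)t^N=\exp\Big(\frac12\sum_{k\ge1}\frac1k\operatorname{Tr}\big(BA_2(\phi^t)\big)^k\Big).$$

It holds analytically for small $t$, since $B$ is bounded and $\|A_2(\phi^t)\|_1=O(|t|^4)$.

It remains to compute the traces. For a Möbius map $\beta$ with $\beta(\mathbb D)\subset\mathbb D$, let $C_\beta$ be the operator $v\mapsto(\beta')^2\,v\circ\beta$, written in the basis $e^2_k$. Then $C_\beta C_{\tilde\beta}=C_{\tilde\beta\beta}$. If $\beta$ maps $\mathbb D$ into its interior and has multiplier $q$, then $C_\beta$ is of trace class with eigenvalues $q^2,q^3,\dots$. Its trace is $q^2/(1-q)$.

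By Möbius invariance, the kernel (3.2) for $p=2$ equals $\beta'(z)^2(1-\beta(z)w)^{-4}$ with $\beta=\iota\psi^{-1}\varphi$. Thus $M_2(\varphi,\psi)=C_{\iota\psi^{-1}\varphi}$, and

$$A_2(\phi)_{ba}=C_{\iota\phi_a^{-1}\phi_b}\quad(a\ne b),\qquad B_{ab}=\sum_\lambda C_{\phi_b^{-1}\lambda\phi_a\iota}.$$

The last sum runs over the letters with source $a$ and target $b$.

The terms of $\operatorname{Tr}(BA_2)^k$ are therefore indexed by the cyclically reduced words $\gamma=\lambda_k\cdots\lambda_1$. The term of $\gamma$ is the trace of $C_{(\phi_a\iota)^{-1}\gamma\,\phi_a\iota}$, where $a$ is the source of $\lambda_1$. It equals $q_\gamma^2/(1-q_\gamma)$.

Let $\Gamma^t$ be the group of the datum in Remark 2.7. We have shown that $\sum a_N(\infty)t^N=Z(\Gamma^t)$ for small $t\ne0$. By Corollary 3.7 and Lemma 4.2, both sides are holomorphic on a punctured disc of radius greater than one. So they agree at $t=1$. $\square$

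We can now prove the main result.

**Theorem 4.4.** *For every classical datum and every positive multiple $c$ of $n$, the series $F_c$ converges absolutely. There are holomorphic functions $F^{(0)},F^{(1)},\dots$ of the datum such that, for every $J\ge0$,*

$$\Big|F_c-\sum_{j<J}F^{(j)}c^{-j}\Big|\le C\,c^{-J}.$$

*The constant depends only on $J$, $g$, $s$, the orders of the elliptic generators and the margin. The leading term is*

$$F^{(0)}=Z(\Gamma)=\prod_{[\gamma]\ \mathrm{primitive}}\ \prod_{k\ge2}(1-q_\gamma^k)^{-1/2}.$$

*Proof.* Convergence follows from Corollary 3.7, and $a_0=1$. For $N\ge1$, Lemma 2.8 and Corollary 3.7 allow us to apply Lemma A.1 to $a_N$, with $M=C\vartheta^N$ and $D\le e^{C\sqrt N}$. Let $a_{N,j}$ be the Taylor coefficients of $a_N$ in $1/c$. They are holomorphic in the datum, and for each $J$ we get

$$|a_{N,J}|\le C_J\vartheta^Ne^{C_J\sqrt N},\qquad\Big|a_N(c)-\sum_{j<J}a_{N,j}c^{-j}\Big|\le C_J\vartheta^Ne^{C_J\sqrt N}c^{-J}.$$

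Both bounds are summable in $N$. Put $F^{(j)}=\sum_Na_{N,j}$. The value of $F^{(0)}$ is given by Proposition 4.3. $\square$

Since $Z(\Gamma)\ne0$, the block has no zeros on a given compact set of data once $c$ is large. The free energy $\log F_c$ then has an expansion in $1/c$ as well, with no term of order $c$.

Let $x\in\mathbb C$ lie in the common exterior of the discs. Add a small disc $\phi_0(z)=x+\varepsilon z$ to the configuration, and insert the vector $\varepsilon^{-2}L_{-2}\mathbf 1$ there in Definition 2.6. Dividing the resulting series by $F_c$ defines the expectation $\langle T(x)\rangle_\Gamma$. In another local coordinate $y$ on $Y$, the usual transformation law sets

$$\langle T(y)\rangle_\Gamma=x'(y)^2\langle T(x)\rangle_\Gamma+\tfrac c{12}Sx(y).$$

**Corollary 4.5.** *As $c\to\infty$ through the multiples of $n$, the equation $\eta''+\frac6c\langle T(y)\rangle_\Gamma\,\eta=0$ converges locally uniformly on this region to $\eta''+\frac12Sx(y)\,\eta=0$. The limit equation has projective monodromy group $\Gamma$, and trivial projective monodromy around every sewing circle.*

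*Proof.* We have $\|L_{-2}\mathbf 1\|=\sqrt{c/2}$. The proof of Corollary 3.7, with $m+1$ discs, shows that the series with the insertion is $O(\sqrt c)$. Since $F_c\to Z(\Gamma)\ne0$, we get $c^{-1}\langle T(x)\rangle_\Gamma\to0$. The uniformising coordinate $x(y)$ is a ratio of two solutions of the limit equation, which gives the monodromy. $\square$

## 5. The Hyperelliptic Case

Take $g=0$ and all $n_j=2$. Then $Y=\mathbb P^1$, the curve $X$ is a double cover of genus $s-1$, and $\tau$ is the covering involution. The series $F_c$ is the $2s$-point vacuum block with all weights equal to $c/32$.

Every choice of real branch points $p_1<\dots<p_{2s}$, paired with their neighbours, arises in this way. By Koebe's theorem, the complement of the slits $[p_{2j-1},p_{2j}]$ is conformal to a domain bounded by $s$ disjoint circles. By uniqueness, we may take the map to commute with complex conjugation. Let $\gamma_j$ be reflection in the $j$-th circle followed by conjugation. This involution exchanges the two sides of the circle, and on the circle it reglues the slit. Enlarging the discs slightly gives a classical datum.

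Theorem 4.4 and Corollary 4.5 therefore hold for all lengths and positions of the slits. For the vacuum block, this justifies the monodromy computation used in [19] and [14] for the second Rényi entropy of any number of intervals.

For $s=2$ all complex cross-ratios are covered. Take $\gamma_1(x)=q/x$ and $\gamma_2(x)=1/x$ with $0<|q|<1$. Take the discs $|x|\le r_1$ and $|x|\ge r_2$, where $|q|^{1/2}<r_1<r_2<1$. The group is infinite dihedral, and its only primitive class is that of $x\mapsto qx$. Hence, on the whole punctured disc,

$$\lim_{c\to\infty,\ c\text{ even}}F_c=\prod_{k\ge2}(1-q^k)^{-1/2}.\tag{5.1}$$

We check the first term directly. Level $M$ on each circle contributes a multiple of $q^{M/2}$, and odd levels vanish by the symmetry $x\mapsto-x$. After this scaling, both equivariant states vanish on $L_{-2}\mathbf 1$ and $L_{-4}\mathbf 1$, and take the value $c/2$ on $L_{-2}^2\mathbf 1$. In the basis $L_{-4}\mathbf 1$, $L_{-2}^2\mathbf 1$,

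$$G_4=\begin{pmatrix}5c&3c\\3c&c(c+8)/2\end{pmatrix},\qquad\text{so}\qquad F_c=1+\frac{5c}{2(5c+22)}\,q^2+O(q^3).$$

The coefficient tends to $\frac12$, in agreement with (5.1). We also read off $F^{(1)}=-\frac{11}5q^2+O(q^3)$.

## Appendix A. Rational Functions Bounded on a Progression

This appendix proves the interpolation statement used in Lemma 3.5 and Theorem 4.4. The method is that of [9].

**Lemma A.1.** *Let $n$ and $D$ be positive integers. Let $y$ be a function on the positive multiples of $n$ with $|y|\le M$. Suppose that for $c>D$ it agrees with a rational function $P/Q$, where $\deg Q\le D$ and the zeros of $Q$ lie in $|c|\le D$.*

*Then $P/Q$ has a Taylor series $\sum y_jc^{-j}$ at infinity. For all $J\ge0$ and all positive multiples $c$ of $n$,*

$$|y_J|\le CMD^{4J},\qquad\Big|y(c)-\sum_{j<J}y_jc^{-j}\Big|\le CMD^{4J}c^{-J},$$

*where $C$ depends only on $J$ and $n$.*

*Proof.* Since $y$ is bounded, $\deg P\le\deg Q$. Put $x=1/c$. Then $P/Q=p(x)/q(x)$, where $\deg p\le D$ and $q(x)=\prod(1-c_ix)$, the $c_i$ being the zeros of $Q$. For complex $|x|\le1/(2D^2)$ we have $\frac12\le|q(x)|\le2$.

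Put $\delta=1/(4nD^2)$, and let $\|\cdot\|$ be the supremum norm on $[0,\delta]$. Markov's inequality states that $\|p'\|\le2D^2\delta^{-1}\|p\|$. Every point of $[0,\delta]$ is within $n\delta^2$ of a point $1/c$ of that interval with $n\mid c$. At such points $|p|\le2M$. Therefore

$$\|p\|\le2M+2nD^2\delta\,\|p\|=2M+\tfrac12\|p\|.$$

So $\|p\|\le4M$. Repeating Markov's inequality gives $\|p^{(j)}\|\le4M(8nD^4)^j$. Cauchy's estimate gives $\|(1/q)^{(j)}\|\le2\,j!\,(4D^2)^j$. Hence $\|(p/q)^{(J)}\|\le CMD^{4J}$.

This proves the first bound and, by Taylor's theorem, the second bound for $c\ge1/\delta$. For $c<1/\delta$ we have $D^4/c\ge1/(4n)$. In that range the second bound follows from the first and from $|y(c)|\le M$. $\square$

## References

1. J. E. Andersen, *The Witten–Reshetikhin–Turaev invariants of finite order mapping tori I*, J. reine angew. Math. 681 (2013).
2. J. E. Andersen and R. Kashaev, *A TQFT from quantum Teichmüller theory*, Comm. Math. Phys. 330 (2014). (Background on the $SL_2(\mathbb R)$ theory.)
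3. J. E. Andersen and J. Grove, *Automorphism fixed points in the moduli space of semi-stable bundles*, Q. J. Math. 57 (2006).
4. G. Anderson, A. Guionnet and O. Zeitouni, *An Introduction to Random Matrices*, Cambridge University Press, 2010.
5. G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes and Y. Xie, *Virasoro conformal blocks and modular functor from Liouville CFT*, arXiv:2610.03540.
6. F. A. Berezin, *The Method of Second Quantization*, Academic Press, 1966.
7. M. Beşken, S. Datta and P. Kraus, *Semi-classical Virasoro blocks: proof of exponentiation*, JHEP 01 (2020), 109.
8. L. Borisov, M. Halpern and C. Schweigert, *Systematic approach to cyclic orbifolds*, Int. J. Mod. Phys. A 13 (1998).
9. C.-F. Chen, J. Garza-Vargas, J. Tropp and R. van Handel, *A new approach to strong convergence*, arXiv:2405.16026. For Haar matrices see Part II, by Chen, Garza-Vargas and van Handel.
10. M. Cho, S. Collier and X. Yin, *Recursive representations of arbitrary Virasoro conformal blocks*, arXiv:1703.09805.
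11. B. Collins and S. Matsumoto, *On some properties of orthogonal Weingarten functions*, J. Math. Phys. 50 (2009).
12. B. Collins and P. Śniady, *Integration with respect to the Haar measure on unitary, orthogonal and symplectic group*, Comm. Math. Phys. 264 (2006).
13. H. Desiraju, P. Ghosal and A. Prokhorov, *Proof of Zamolodchikov conjecture for semi-classical conformal blocks on the torus*, preprint (2024).
14. T. Faulkner, *The entanglement Rényi entropies of disjoint intervals in AdS/CFT*, arXiv:1303.7221.
15. E. Frenkel and D. Ben-Zvi, *Vertex Algebras and Algebraic Curves*, 2nd ed., Amer. Math. Soc., 2004.
16. M. Gerbershagen and J. Hollweck, *Exponentiation of higher-point and higher-genus Virasoro conformal blocks in the semiclassical limit*, arXiv:2606.18345.
17. S. Giombi, A. Maloney and X. Yin, *One-loop partition functions of 3D gravity*, JHEP 08 (2008), 007.
18. M. Gorelik and V. Kac, *On simplicity of vacuum modules*, Adv. Math. 211 (2007).
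19. T. Hartman, *Entanglement entropy at large central charge*, arXiv:1303.6955.
20. M. Headrick, A. Maloney, E. Perlmutter and I. Zadeh, *Rényi entropies, the analytic bootstrap, and 3D quantum gravity at higher genus*, arXiv:1503.07111.
21. K. Krasnov, *Holography and Riemann surfaces*, Adv. Theor. Math. Phys. 4 (2000).
22. B. Maskit, *Kleinian Groups*, Springer, 1988.
23. A. McIntyre and L. Takhtajan, *Holomorphic factorization of determinants of Laplacians on Riemann surfaces and a higher genus generalization of Kronecker's first limit formula*, Geom. Funct. Anal. 16 (2006).
24. S. Shenker and X. Yin, *Vector models in the singlet sector at finite temperature*, arXiv:1109.3519.
25. L. Takhtajan and L.-P. Teo, *Liouville action and Weil–Petersson metric on deformation spaces, global Kleinian reciprocity and holography*, Comm. Math. Phys. 239 (2003).
26. H. Verlinde, *Conformal field theory, two-dimensional quantum gravity and quantization of Teichmüller space*, Nuclear Phys. B 337 (1990).
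27. X. Yin, *Partition functions of three-dimensional pure gravity*, Commun. Number Theory Phys. 2 (2008).
28. Al. B. Zamolodchikov, *Conformal symmetry in two-dimensional space: recursion representation of conformal block*, Theoret. Math. Phys. 73 (1987).
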